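\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{problem}{Open Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\delta}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ring}{\mathcal{R}}
\newcommand{\snap}{\overline{\Gamma}}
\newcommand{\relax}{}
\newcommand{\Rlx}{\textsc{Relax}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\cost}{\mathrm{cost}}

\title{Faster Fully Dynamic SSSP via Thin Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We maintain exact single-source distances in an unweighted digraph under edge
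insertions and deletions with worst-case update and query time $n^{7/4+o(1)}$
using randomization, and $O(n^{1.89})$ deterministically. The previous bounds,
due to van den Brand and Karczmarz~\cite{BK23}, were $O(n^{1.933})$ and
$O(n^{1.969})$. The recent advances in matrix multiplication lower their
exponents only to $1.929$ and $1.967$.

Both algorithms run a breadth-first search that jumps between thin layers and
reads only a few coefficients of each walk-counting polynomial. The
deterministic one also uses a new subcubic algorithm for finding a small vertex
set whose removal anticipates the effect of any few deletions on most distances.

We do not determine the optimal exponent. We show that an exponent below $5/3$
would beat both standard algorithms for a hinted min-plus problem.
\end{abstract}

\section{Introduction}

In the fully dynamic single-source shortest paths (SSSP) problem, an unweighted
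digraph on $n$ vertices undergoes insertions and deletions of single edges. A
query asks for the distances from a given vertex to all the others.
Breadth-first search answers a query in $O(n^2)$ time. Under the combinatorial
Boolean matrix multiplication conjecture, any polynomial improvement needs
algebraic techniques~\cite{AW14}.

For the distance between a \emph{single pair} of vertices, subquadratic bounds
go back to Sankowski~\cite{San05} and have improved steadily
\cite{BNS19,BFN22,KS23}. The latest is the $O(n^{1.58})$ bound of van den Brand,
Karczmarz and Patel~\cite{BKP26}. These data structures spend at least linear
time on a query pair, so they give no subquadratic bound for $n$ pairs.

The first subquadratic bounds for exact \emph{single-source} distances were
obtained by van den Brand and Karczmarz~\cite{BK23}: $O(n^{1.969})$
deterministically and $O(n^{1.933})$ with randomization. We know of no later
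improvement. Both bounds are far from the single-pair bound, and neither reaches
$n^{1.92}$ for any value of the matrix multiplication exponents. This leaves the
following question.

\begin{problem}\label{p:main}
What is the least exponent of the worst-case operation time for exact fully
dynamic SSSP in unweighted digraphs, with and without randomization?
\end{problem}

\subsection{Our results}

\paragraph{SSSP} We improve both bounds. Below, $\omega$ is the matrix
multiplication exponent and $\rho$ is defined by $\omega(1,\rho,1)=1+2\rho$. It
is now known that $\omega\le 9/4$ and $\rho=1/2$ (Theorem~\ref{t:mm}).

\begin{theorem}\label{t:main}
Let $G$ be an unweighted digraph subject to single-edge insertions and
deletions. The exact distances from any query source to all vertices can be
reported by:
\begin{itemize}
\item a deterministic data structure with $O(n^{1.89})$ worst-case update and
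query time (Theorem~\ref{t:det});
\item a Monte Carlo data structure with $n^{(3+\rho)/2+o(1)}=n^{7/4+o(1)}$
worst-case update and query time, correct with high probability against an
adaptive adversary (Theorem~\ref{t:rand}).
\end{itemize}
\end{theorem}

The table separates the effect of the algorithms from that of faster matrix
multiplication. It lists exponents, rounded up.
\begin{center}
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{deterministic} & \multicolumn{2}{c}{randomized}\\
 & \cite{BK23} & here & \cite{BK23} & here\\ \hline
in terms of $\omega,\rho$ & $2-\frac{1-\rho}{15}$ & $2-\frac{3-\omega}{7}$
  & $2-\frac{1-\rho}{7}$ & $2-\frac{1-\rho}{2}$\\[2pt]
matrix multiplication as of 2023 & $1.969$ & $1.911$ & $1.933$ & $1.765$\\
matrix multiplication as of 2026 & $1.967$ & $1.890$ & $1.929$ & $1.750$
\end{tabular}
\end{center}
The entry $1.890$ uses rectangular multiplication and is slightly better than
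the formula above it. The deterministic bound also improves the bound
of~\cite{BK23} for deterministic fully dynamic reachability.

\paragraph{Shortest paths trees} By \cite[Lemma~4.1 and Remark~4.3]{BK23},
which build on~\cite{KMS22}, a single-source distances data structure with
worst-case update and query time $T$ yields one that reports a shortest paths
tree. For any $b\in[1,n]$, its update and query time is $O(nT/b+nb)$. The
reduction preserves determinism and correctness against an adaptive adversary.
Taking $b=\sqrt T$ gives the following, in place of the earlier $O(n^{1.985})$
and $O(n^{1.967})$.

\begin{corollary}
Shortest paths trees from a query source can be reported with worst-case update
and query time $O(n^{1.945})$ deterministically, and $n^{15/8+o(1)}$ with
randomization against an adaptive adversary.
\end{corollary}

\paragraph{What remains open} Theorem~\ref{t:main} does not settle Open
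Problem~\ref{p:main}. The known conditional lower bound is $n^{1+\rho-o(1)}$,
under a hinted matrix-vector conjecture~\cite{BNS19}. In
Section~\ref{s:barrier} we give a reduction that points to a higher barrier, at
$n^{5/3}$. We could not close the gap between $5/3$ and $7/4$, nor attain $7/4$
deterministically.

\subsection{Further related work}
Van den Brand and Nanongkai~\cite{BN19} maintain $(1+\epsilon)$-approximate
single-source distances in weighted digraphs in $O(n^{1.823})$ time for constant
$\epsilon$. For unweighted digraphs, our randomized bound is smaller even though
it is exact. Faster approximate algorithms exist for undirected
graphs~\cite{BFN22}.

\subsection{Technical ideas}
Our algebraic tool is Sankowski's lazy inverse of a polynomial
matrix~\cite{San04,San05}, used for counting walks either exactly or modulo a
random prime~\cite{KS02,DI05}. Reading only selected coefficients of this
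inverse was used for approximation in~\cite{BN19}. We select them adaptively,
which gives exact answers.

We replace hitting sets by thin layers of the search itself. That one of many
consecutive layers is small is a classical observation~\cite{ET75}, also used
for shortest paths in~\cite{GW20,HT26}. We combine it with a binary search over
the targets, so that each target pays for the pending updates only
polylogarithmically many times.

The deterministic algorithm follows \cite{Tho05,ACK17,GW20,BK23} in working in
phases and setting congested vertices aside. There, congested vertices are found
by processing one source after another. We process all sources at once and never
extract a path. Our procedure is related to the computation of blocking flows
from path counts by Cohen~\cite{Coh95} and by Haeupler, Hershkowitz and
Saranurak~\cite{HHS23}, and to the folklore doubling algorithm for fractional
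matchings.

\subsection{Organization}
Section~\ref{s:prelim} fixes notation and Section~\ref{s:outline} gives an
outline. Section~\ref{s:search} develops the search used by both data
structures. Section~\ref{s:robust} describes the deterministic preprocessing.
The two parts of Theorem~\ref{t:main} are proved in Sections~\ref{s:det}
and~\ref{s:rand}; the latter depends only on Section~\ref{s:search}.
Section~\ref{s:barrier} contains the reduction, and Appendix~\ref{s:algebraic}
the algebraic data structure.

\section{Preliminaries}\label{s:prelim}

All graphs are unweighted digraphs on a vertex set $V$ of size $n$. We write
$\dist_G(u,v)$ for distances. A walk \emph{leaves} a vertex $j$ if it uses an
edge with tail $j$. For $X\subseteq V$, the graph $G-X$ is $G$ without the edges
whose \emph{tail} is in $X$. Its walks are thus the walks of $G$ that leave no
vertex of $X$. For a path $Q$, $Q[c,v]$ is its subpath from $c$ to $v$.

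Throughout, $h$ is an even integer with $2\le h<n$. Let $w_G(u,v,k)$ be the
number of $u\to v$ walks in $G$ of length at most $k$; it is $0$ for $k<0$. A
graph has at most $(h+1)n^{h+1}\le n^{h+2}$ walks of length at most $h$.

We use the word RAM with $\Theta(\log n)$-bit words, and $\Ot(\cdot)$ hides
$n^{o(1)}$ factors. Let $\omega(a,b,c)$ be the exponent of multiplying an
$n^a\times n^b$ by an $n^b\times n^c$ matrix over $\mathbb{Q}$. It is symmetric
in its arguments. Put $\MM(n^a,n^b,n^c)=n^{\omega(a,b,c)}$. After clearing
denominators, a bilinear algorithm over $\mathbb{Q}$ multiplies integer matrices
with $\beta$-word entries in $\Ot(\beta\cdot\MM(\cdot,\cdot,\cdot))$ time.
Kronecker substitution extends this to polynomials of degree $h$, at an extra
factor of $h$. The standard bounds $2\le\omega(1,k,1)\le 2+k(\omega-2)$ for
$k\in[0,1]$ give $1/2\le\rho\le 1/(4-\omega)$.

The next theorem extends OpenAI's bound $\omega\le 9/4$~\cite{Ope26}. We use it
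only to evaluate exponents.

\begin{theorem}[\cite{Uzn26}, see also \cite{ABZ26}]\label{t:mm}
We have $\omega(1,k,1)=2$ for $0\le k\le 1/2$, and
$\omega(1,k,1)\le 1+k+\frac1{4k}$ for $k\ge 1/2$. In particular, $\rho=1/2$.
\end{theorem}

\section{Technical outline}\label{s:outline}

\paragraph{Reading one coefficient} The lazy inverse stores the numbers
$w(u,v,k)$, $k\le h$, for a recent \emph{snapshot} of the graph. The later
updates are represented by a correction of rank $O(n^\rho)$. Suppose we want the
distance from a set $X$ to a vertex $v$, if it is at most $h$. Reading all
relevant counts costs $|X|h$. However, the test
$\sum_{u\in X}w(u,v,k)>0$ is monotone in $k$, and it reads just one stored
number per source. The correction is linear in the sources, so it can be
aggregated over $X$ in advance. Modulo a small prime, a binary search on $k$
therefore takes $\Ot(|X|+hn^\rho)$ time.

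\paragraph{Jumping between thin layers} Given one layer of the breadth-first
search, we find the next $h$ layers in this way, and continue from the smallest
of the last $h/2$. The layers we start from have $O(n/h)$ vertices in total. This
leads to the bound $n^2/h+hn^{1+\rho}$, which is $n^{7/4}$ for $h=n^{1/4}$.

\paragraph{Exact counting} Without randomization, a count occupies $\Theta(h)$
words, which cancels the factor $h$ that we saved. We avoid reading most counts.
Zero counts are skipped, and a test stops soon after it finds a source that
really reaches $v$. What remains is the cost of \emph{misleading} pairs, which
are close in the snapshot but no longer close in the current graph.

One deletion may create $\Theta(n^2)$ such pairs. To prevent this, we remove a
small set $C$ in advance. It is chosen so that, for any small $D$, few pairs are
farther apart in $G-D$ than in $G-C$. The vertices of $C$ become additional
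sources, and they are protected recursively by smaller sets. We find $C$ by
putting a tiny mass on every short walk and doubling it $\Ot(h)$ times. Each
doubling takes $O(h)$ matrix products.

\section{Searching from thin layers}\label{s:search}

Fix a modulus $q$, and let $\beta$ be the number of words in a residue. Put
\[
\ring=\Z_q[x]/\langle x^{h+1}\rangle,\qquad F=h\beta n^\rho .
\]
For a graph $\Gamma$ with adjacency matrix $A$, let
$N_\Gamma=(I-xA)^{-1}=\sum_{k=0}^h x^kA^k$ over $\ring$. For $k\le h$, the
coefficient of $x^k$ in $N_\Gamma[u,v]/(1-x)$ is $w_\Gamma(u,v,k)$ modulo $q$.

\begin{theorem}[{after \cite{San04,San05}, proof in
Appendix~\ref{s:algebraic}}]\label{t:lazy}
There is a deterministic data structure for a graph $\Gamma$ under single-edge
updates, with initialization time $\Ot(h\cdot\MM(n\beta,n,n))$ and worst-case
update time $\Ot(nF)$, that stores:
\begin{itemize}
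\item for some earlier version $\snap$ of $\Gamma$ (the \emph{snapshot}), all
residues $w_{\snap}(u,v,k)\bmod q$ with $0\le k\le h$, each with a bit telling
whether it is zero;
\item matrices $L\in\ring^{V\times m}$ and $R\in\ring^{m\times V}$, where
$m=O(n^\rho)$, such that $N_\Gamma=N_{\snap}+LR$.
\end{itemize}
\end{theorem}

Let $X,B\subseteq V$, and give each $u\in X$ an \emph{offset}
$o(u)\in\{0,\dots,h\}$. Define $L_X=\sum_{u\in X}x^{o(u)}L[u,\cdot]$ and
$R_B=\sum_{v\in B}R[\cdot,v]$. For $0\le k\le h$,
\begin{equation}\label{e:test}
\sum_{u\in X,\,v\in B}w_\Gamma(u,v,k-o(u))\equiv
\sum_{u\in X,\,v\in B}w_{\snap}(u,v,k-o(u))+[x^k]\frac{L_XR_B}{1-x}\pmod q .
\end{equation}
Given $L_X$ and $R_B$, the last term can be computed in $\Ot(F)$ time. The left
side is an integer in $[0,n^{h+2}]$. It is positive iff
$o(u)+\dist_\Gamma(u,v)\le k$ for some $u\in X$ and $v\in B$.

In this section we assume that all zero tests are \emph{faithful}: a tested
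residue is zero only if the count it represents is zero. This always holds if
$q>n^{h+2}$.

\paragraph{Target sets} The graph does not change during a query. A query keeps
a set $U$ of targets, with labels $t(v)\in\{0,\dots,h,\infty\}$. Let $U_\infty$
be the set of targets labeled $\infty$. This set will only shrink during the
query.

For each data structure used with $U$, we keep a balanced binary tree with leaf
set $V$. A node with leaf set $B$ stores $R_{B\cap U_\infty}$. The tree is built
in $\Ot(nF)$ time, and a removal from $U_\infty$ costs $\Ot(F)$. So each tree
costs $\Ot(nF)$ per query, and we account for this separately.

\paragraph{Relaxing many sources} The operation $\Rlx(\Gamma,X,o,U)$ is defined
as follows. Let
\[
f(v)=\min_{u\in X}\bigl(o(u)+\dist_\Gamma(u,v)\bigr).
\]
For each $v\in U$ with $f(v)\le h$, the operation sets
$t(v):=\min(t(v),f(v))$. We call a pair $(u,v)\in X\times U$ \emph{misleading}
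for this call if some integer $k\le h$, smaller than the label of $v$ before the
call, satisfies
\begin{equation}\label{e:mislead}
o(u)+\dist_{\snap}(u,v)\le k<o(u)+\dist_\Gamma(u,v).
\end{equation}

\begin{lemma}\label{l:relax}
$\Rlx(\Gamma,X,o,U)$ can be performed in
$\Ot\bigl(|X|n+(|X|+z)F+\beta\mu\bigr)$ time. Here $z$ is the number of targets
with a finite label after the call, and $\mu$ is the number of misleading pairs.
\end{lemma}

\begin{proof}
Call $(u,v)$ a \emph{$k$-candidate} if $w_{\snap}(u,v,k-o(u))\ne0$. The stored
bit decides this in constant time. Only $k$-candidates contribute to the
snapshot sum in~\eqref{e:test}.

We first find the targets $v\in U_\infty$ with $f(v)\le h$, treating the sources
$u\in X$ one at a time. For the current $u$, scan $U_\infty$. For each
$h$-candidate $(u,v)$, add its stored count to an accumulator at every ancestor
of $v$ in the tree. We can now evaluate~\eqref{e:test} for $\{u\}$,
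$B\cap U_\infty$ and $k=h$ at any node $B$ in $\Ot(F)$ time. Starting at the
root, explore the children of each node whose value is positive. The leaves with
a positive value are exactly the $v\in U_\infty$ with
$o(u)+\dist_\Gamma(u,v)\le h$. Give them the label $h$, which removes them from
$U_\infty$.

If $y$ targets are found for $u$, we evaluate $O(1+y\log n)$ nodes. Each
candidate read costs $\Ot(\beta)$, and either its target is found or the pair is
misleading with $k=h$. No target is found twice. Since $\beta\le F$, this step
fits in the claimed bound.

Now every target with $f(v)\le h$ has a finite label that is at least its
desired value. For each of the $z$ targets with a finite label, we find the
desired value by binary search over $k<t(v)$. It remains to decide whether
$f(v)\le k$.

Fix an order of $X$, and compute $L_{X'}$ for all its prefixes $X'$. This is
done once per call, in $\Ot(|X|F)$ time. Given $v$ and $k$, list the
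$k$-candidates $(u,v)$ in $O(|X|)$ time. For $y=1,2,4,\dots$, take the longest
prefix $X'$ containing at most $y$ candidates, and evaluate~\eqref{e:test} for
$X'$, $\{v\}$ and $k$. This costs $\Ot(F+\beta y)$. If the value is positive,
then $f(v)\le k$ and we stop. If it is zero and $X'=X$, then $f(v)>k$ and we
stop.

Suppose we reach some $y\ge2$. The previous prefix then had exactly $y/2$
candidates and the value zero, so all these candidates are misleading. Hence the
test costs $\Ot(|X|+F+\beta\mu_v)$, where $\mu_v$ is the number of misleading
pairs with target $v$. We sum this over $O(\log h)$ tests for each of the
$z\le n$ targets.
\end{proof}

\paragraph{Stages} Consider a query with source $s$ in a graph $G$. Write
$\phi(v)=\dist_G(s,v)$, and let $V_a=\{v:\phi(v)=a\}$. Each vertex is given a
nonnegative cost, and the cost of a set is the sum of the costs of its vertices.

The query runs in stages, each with an \emph{anchor} $a$. When a stage begins,
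we know the layers $V_0,\dots,V_b$ for some $b\in[a,a+h)$. The remaining
vertices form the set $U$ and are labeled $\infty$. Initially $a=b=0$. A
shortest path from $s$ to any $v\in U$ crosses $V_a$, so
\begin{equation}\label{e:layer}
\phi(v)=a+\min_{u\in V_a}\dist_G(u,v)\qquad\text{for all }v\in U.
\end{equation}
The stage must give each $v\in U$ with $\phi(v)\le a+h$ the label $\phi(v)-a$,
and leave all other labels infinite. The vertices with finite labels are then
removed from $U$.

If $V_{a+h}=\emptyset$, the vertices still in $U$ are unreachable and the query
ends. Otherwise the next anchor is the index $a'\in(a+h/2,a+h]$ for which
$\cost(V_{a'})$ is least.

\begin{lemma}\label{l:anchors}
There are $O(n/h)$ stages. The anchor layers other than $V_0$ have total cost at
most $(2/h)\cost(V)$.
\end{lemma}

\begin{proof}
Consecutive anchors differ by more than $h/2$. This bounds the number of stages,
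and shows that the intervals $(a+h/2,a+h]$ are pairwise disjoint. Each interval
contains $h/2$ layers, of which we choose the cheapest.
\end{proof}

\section{Anticipating deletions}\label{s:robust}

The next lemma plays the role of \cite[Lemma~3.2]{BK23}. Let
$\kappa=\lceil\log_2(h+2)\rceil$.

\begin{lemma}\label{l:robust}
Given a graph $G$, a set $X\subseteq V$ and an integer $\tau\ge1$, one can
deterministically compute, in $\Ot(h^2\cdot\MM(nh,n,n))$ time, a set
$C\subseteq V$ and numbers $\lambda(u,j)\ge0$ for $u\in X$, $j\in V$, such that:
\begin{enumerate}[(a)]
\item $|C|\le 3\kappa hn|X|/\tau$;
\item $\sum_{u\in X}\lambda(u,j)\le3\tau$ for every $j\in V$;
\item for every $D\subseteq V$ and $u\in X$, at most
$\sum_{j\in D}\lambda(u,j)$ vertices $v$ satisfy both $\dist_{G-C}(u,v)\le h$ and
$\dist_{G-C}(u,v)<\dist_{G-D}(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We implicitly assign \emph{mass} to walks of $G$ that start in $X$. Let
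$\lambda(u,j)$ be the sum, over the walks starting at $u$, of the mass of the
walk times the number of times it leaves $j$. The \emph{load} of $j$ is
$\sum_u\lambda(u,j)$. Initially all masses are zero and $C=\emptyset$. Neither
the masses nor $C$ will ever decrease.

Each pair $(u,v)\in X\times V$ runs its own binary search, starting from
$\lo=-1$ and $\hi=h+1$. We maintain two invariants:
\begin{enumerate}[(I1)]
\item $\dist_{G-C}(u,v)>\lo$;
\item if $\hi\le h$, the $u\to v$ walks of length at most $\hi$ have total mass
at least $1$.
\end{enumerate}

\emph{A pass.} We make $\kappa$ passes. At the start of a pass, each pair with
$\hi-\lo\ge2$ becomes \emph{active} and gets the threshold
$k_{uv}=\lfloor(\lo+\hi)/2\rfloor\in[0,h]$. Let
$M=\lceil(h+3)\log_2n\rceil$. For $i=0,\dots,M$, step $i$ does the following.
\begin{enumerate}
\item For each active pair $(u,v)$, add mass $2^{i-M}$ to every $u\to v$ walk in
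$G-C$ of length at most $k_{uv}$.
\item Deactivate each active pair whose walks have received total mass at least
$1$ in this pass, and set its $\hi$ to $k_{uv}$.
\item Add to $C$ every vertex of load at least $\tau$.
\end{enumerate}
After step $M$, set $\lo:=k_{uv}$ for each pair that is still active.

Invariant (I2) is immediate. A pair that is still active had no eligible walk in
step $M$, since such a walk would have received mass $1$. This proves (I1). Each
pass halves $\hi-\lo$, rounding up, so in the end $\hi=\lo+1$ for every pair.

\emph{Items (a) and (b).} There are at most $n^{h+2}$ eligible walks. Hence step
$0$ of a pass adds at most $1$ to the mass of any pair and to the load of any
vertex. Within a pass, the set of eligible walks only shrinks. So any later step
adds to a pair or a vertex at most twice what the previous step added.

Before a step, a vertex outside $C$ has load less than $\tau$. After the step
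its load is therefore less than $3\tau$. A vertex of $C$ receives no further
load. This proves (b). In the same way, a pair receives mass less than $3$ in
each pass. A walk has at most $h$ edges, so all loads sum to at most
$3\kappa hn|X|$. Every vertex of $C$ has load at least $\tau$, and (a) follows.

\emph{Item (c).} Let $v$ satisfy both conditions. By (I1), the pair $(u,v)$ ends
with $\hi=\lo+1\le\dist_{G-C}(u,v)\le h$. By (I2), the $u\to v$ walks of length
at most $\hi$ have mass at least $1$. They are all shorter than
$\dist_{G-D}(u,v)$, so each of them leaves a vertex of $D$. Thus the walks ending
at $v$ contribute at least $1$ to $\sum_{j\in D}\lambda(u,j)$.

\emph{Implementing a step.} Let $A$ be the adjacency matrix of $G-C$. For
$0\le b\le h$, let $W_b[u,v]=1$ if $(u,v)$ is active and $b\le k_{uv}$, and let
$W_b[u,v]=0$ otherwise. The pair $(u,v)$ gains mass
$2^{i-M}\sum_bW_b[u,v]\,A^b[u,v]$. Define
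\[
Z_a=\sum_{b=a+1}^hW_b\,(A^\top)^{b-a},\qquad\text{so that}\qquad
Z_h=0,\quad Z_a=(W_{a+1}+Z_{a+1})A^\top .
\]
The number of eligible walks from $u$ whose $(a+1)$-st edge has tail $j$ is
$A^a[u,j]\,Z_a[u,j]$. Hence $\lambda(u,j)$ grows by
$2^{i-M}\sum_aA^a[u,j]\,Z_a[u,j]$.

All the matrices $A^a$ and $Z_a$ are obtained by $2h$ products, each of a matrix
with $O(h)$-word entries by a $0/1$ matrix. Split the entries of the first
factor into words, and stack the resulting $O(h)$ matrices. One product then
takes $\Ot(\MM(nh,n,n))$ time. The entrywise operations take $\Ot(h^2n^2)$ time,
so a step costs $\Ot(h\cdot\MM(nh,n,n))$. There are $\kappa(M+1)=\Ot(h)$ steps.
\end{proof}

\section{Deterministic fully dynamic SSSP}\label{s:det}

Let $q$ be the least power of two above $n^{h+2}$. All zero tests are then
faithful, $\beta=O(h)$, and $F=O(h^2n^\rho)$. We assume $h\le n^{1/3}$.

\paragraph{Phases} Let $\Delta=\lceil n/h^3\rceil$. We first describe a data
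structure for one phase of at most $2\Delta$ updates. Let $G_0$ be the graph at
the start of the phase and $G$ the current graph. Let $D$ be the set of tails of
the edges updated so far in the phase. Let $G^-$ be $G_0$ without the edges that
have been deleted at some point of the phase. Then
\[
G-D=G_0-D\subseteq G^-\subseteq G,\qquad |D|\le2\Delta .
\]

\paragraph{Initializing a phase} Put $C_0=V$. Apply Lemma~\ref{l:robust} to
$G_0$ with $X=C_0$ and $\tau=nh^2$. This gives a set $C_1$ of size at most
$3\kappa n/h$, and numbers that we call $\lambda_0(u,j)$.

For $i=1,2,\dots$, as long as $C_i\neq\emptyset$, apply the lemma to $G_0$ with
$X=C_i$ and $\tau=6\kappa hn$. This gives a set $C_{i+1}$ with
$|C_{i+1}|\le|C_i|/2$. Hence $C_{r+1}=\emptyset$ for some $r=O(\log n)$.

We initialize the data structure of Theorem~\ref{t:lazy} for $G$ and for each
graph
\[
\Gamma_i=G^--C_{i+1},\qquad i=0,\dots,r .
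\]
The initialization takes $\Ot(h^2\cdot\MM(nh,n,n))$ time in total. We call the
vertices of $H=D\cup C_1\cup\dots\cup C_r$ \emph{hubs}. There are $\Ot(n/h)$ of
them.

\paragraph{Performing updates} An update changes at most one edge in each of the
$r+2$ maintained graphs, and we pass it on in $\Ot(nF)$ time. We also maintain
$\lambda(u)=\sum_{j\in D}\lambda_0(u,j)$ for all $u$, in $\Ot(nh)$ time.

Call a pair $(u,v)\in C_i\times V$ \emph{damaged at level $i$} if
\[
\dist_{G_0-C_{i+1}}(u,v)\le h\qquad\text{and}\qquad
\dist_{G_0-C_{i+1}}(u,v)<\dist_{G_0-D}(u,v).
\]
The algorithm never lists these pairs. Items (b) and (c) of
Lemma~\ref{l:robust} bound their number:
\begin{enumerate}[(D1)]
\item At level $0$, at most $\lambda(u)$ damaged pairs have source $u$, and
$\sum_u\lambda(u)\le3nh^2|D|=O(n^2/h)$.
\item At each level $i\ge1$, there are at most $18\kappa hn|D|=\Ot(n^2/h^2)$
damaged pairs.
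\end{enumerate}

\paragraph{Answering queries} We run the stages of Section~\ref{s:search} with
$\cost(u)=n+h\lambda(u)$. We keep two target sets, $U\cap H$ and $U\setminus H$.
A stage with anchor $a$ does the following.
\begin{enumerate}
\item Call $\Rlx(G,V_a,0,U\cap H)$. By~\eqref{e:layer}, we now know $\phi(c)$
for every hub $c$ with $\phi(c)\le a+h$.
\item Let $S=\{c\in H:a-h<\phi(c)\le a+h\}$. For $c\in S\cup V_a$, put
$o(c)=\max(0,\phi(c)-a)$.
\item Call $\Rlx(G,D\cap S,o,U\setminus H)$.
\item For $i=r,r-1,\dots,1$, in this order, call
$\Rlx(\Gamma_i,C_i\cap S,o,U\setminus H)$.
\item Call $\Rlx(\Gamma_0,V_a,o,U\setminus H)$.
\end{enumerate}
We refer to the call on $\Gamma_i$ as the \emph{level-$i$ call}. The next three
lemmas concern a fixed stage.

\begin{lemma}\label{l:suffix}
Let $u\in S\cup V_a$ and $v\in U\setminus H$. Let $Q$ be a $u\to v$ path in $G$
with $k:=o(u)+|Q|\le h$.
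\begin{enumerate}[(a)]
\item If $Q$ leaves a vertex of $D$, then $t(v)\le k$ after step 3.
\item If $Q\subseteq G^-$ and $Q$ leaves a vertex of $C_i$, where $i\ge1$, then
$t(v)\le k$ after the level-$i$ call.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be a hub on $Q$. Then
$\phi(c)\le a+o(u)+|Q[u,c]|\le a+h$, and also $a<\phi(v)\le\phi(c)+h$. Hence
$c\in S$ and $o(c)\le o(u)+|Q[u,c]|$. It follows that $o(c)+|Q[c,v]|\le k$.

Taking $c\in D$ proves (a). For (b), let $i'\ge i$ be the largest index such
that $Q$ leaves some $c\in C_{i'}$. Then $Q[c,v]\subseteq\Gamma_{i'}$, so
$t(v)\le k$ after the level-$i'$ call. That call is the level-$i$ call or an
earlier one.
\end{proof}

\begin{lemma}\label{l:correct}
At the end of the stage, each $v\in U$ has the label $\phi(v)-a$ if
$\phi(v)\le a+h$, and the label $\infty$ otherwise.
\end{lemma}

\begin{proof}
Step 1 handles the hubs, so let $v\in U\setminus H$. Every call uses a subgraph
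of $G$, and sources $u$ with $\phi(u)\le a+o(u)$. Thus $t(v)\ge\phi(v)-a$ at all
times. In particular, the label stays infinite if $\phi(v)>a+h$.

Suppose that $\phi(v)\le a+h$. By~\eqref{e:layer}, there is a path $Q$ from
$V_a$ to $v$ of length $\phi(v)-a$. If $Q$ leaves a vertex of $D$,
Lemma~\ref{l:suffix}(a) gives $t(v)\le|Q|$. Otherwise $Q\subseteq G^-$. If $Q$
leaves a vertex of $C_1$, we use Lemma~\ref{l:suffix}(b). If it does not, then
$Q\subseteq\Gamma_0$, and step 5 gives $t(v)\le|Q|$.
\end{proof}

\begin{lemma}\label{l:damaged}
Every misleading pair of the level-$i$ call is damaged at level $i$.
\end{lemma}

\begin{proof}
Let $(u,v)$ be misleading, with $k$ as in~\eqref{e:mislead}. The graph
$\Gamma_i$ only loses edges during the phase, so its snapshot is a subgraph of
$G_0-C_{i+1}$. Therefore
\[
o(u)+\dist_{G_0-C_{i+1}}(u,v)\le k\le h .
\]
Suppose that the pair is not damaged. Then there is a $u\to v$ path
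$Q\subseteq G_0-D\subseteq G^-$ with $o(u)+|Q|\le k$. By the second inequality
of~\eqref{e:mislead}, $Q$ is not a path of $\Gamma_i$. So it leaves a vertex of
$C_{i+1}$, and in particular $i<r$. By Lemma~\ref{l:suffix}(b), we had
$t(v)\le k$ before the level-$i$ call. This contradicts the definition of a
misleading pair.
\end{proof}

\begin{lemma}\label{l:time}
A query takes $\Ot(n^2/h+nF)$ time.
\end{lemma}

\begin{proof}
By (D1), $\cost(V)=O(n^2)$. Let $Y$ be the union of the anchor layers other than
$V_0$. Lemma~\ref{l:anchors} gives $\cost(Y)=O(n^2/h)$, that is,
\begin{equation}\label{e:Y}
|Y|=O(n/h)\qquad\text{and}\qquad\sum_{u\in Y}\lambda(u)=O(n^2/h^2).
\end{equation}
Consecutive anchors differ by more than $h/2$, so a hub belongs to $S$ in at
most four stages. The source sets of all calls thus have total size $\Ot(n/h)$.
Each vertex is a target with a finite label in at most one stage, and a stage
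makes $O(\log n)$ calls. So the terms $|X|n+(|X|+z)F$ of Lemma~\ref{l:relax} sum
to $\Ot(n^2/h+nF)$. This bound also covers the $O(\log n)$ trees, the comparison
of layer costs, and $\Ot(n)$ bookkeeping per stage.

It remains to count the misleading pairs over all stages.
\begin{itemize}
\item Step 1 has at most $(|Y|+1)|H|=\Ot(n^2/h^2)$ pairs altogether.
\item Step 3 has at most $4|D|n=O(n^2/h^3)$ pairs altogether.
\item Step 4 has $\Ot(n^2/h^2)$ misleading pairs, by Lemma~\ref{l:damaged} and
(D2).
\item Step 5 has at most $n+\sum_{u\in Y}\lambda(u)=O(n^2/h^2)$ misleading
pairs, by Lemma~\ref{l:damaged}, (D1) and~\eqref{e:Y}.
\end{itemize}
Each of them costs $\Ot(\beta)=\Ot(h)$, for a total of $\Ot(n^2/h)$.
\end{proof}

\paragraph{Deamortization} We overlap the phases in the usual
way~\cite{Tho05,ACK17}. A new phase starts every $\Delta$ updates. Its
initialization is spread over the next $\Delta/2$ updates, and reads a separate
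copy of the graph that is frozen meanwhile. During the following $\Delta/2$
updates, the new data structure and the copy catch up by processing two updates
at a time. The data structure then answers the queries for $\Delta$ more
updates. The first phase is initialized in advance and answers the queries for
its whole duration. The worst-case update and query time is therefore
\begin{equation}\label{e:total}
\Ot\left(\frac{n^2}{h}+h^2n^{1+\rho}+\frac{h^5\cdot\MM(nh,n,n)}{n}\right).
\end{equation}

\paragraph{Setting the parameters} Let $h=\Theta(n^\gamma)$. The
bound~\eqref{e:total} is $\Ot(n^{2-\gamma})$ provided that
\[
3\gamma\le1-\rho\qquad\text{and}\qquad\omega(1,1+\gamma,1)\le3-6\gamma .
\]
Both conditions hold for $\gamma=(3-\omega)/7$. Indeed,
$1-\rho\ge\frac{3-\omega}{4-\omega}\ge\frac{3-\omega}{2}$ and
$\omega(1,1+\gamma,1)\le\omega+\gamma$. By Theorem~\ref{t:mm}, they also hold
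for $\gamma=0.1107$, since
\[
\omega(1,1.1107,1)\le 2.1107+\frac1{4.4428}<2.3358=3-6\cdot0.1107 .
\]
This proves the first part of Theorem~\ref{t:main}.

\begin{theorem}\label{t:det}
There is a deterministic data structure for an unweighted digraph under
single-edge updates that reports the exact distances from any query source, with
polynomial preprocessing time and $O(n^{1.89})$ worst-case update and query
time. In terms of $\omega$ alone, the time is $n^{2-(3-\omega)/7+o(1)}$.
\end{theorem}

\section{Randomized improvements}\label{s:rand}

Modulo a small prime, a misleading pair costs no more than any other pair. We
can then drop the phases and the hubs.

Let $c$ be a large constant, and let $q$ be a uniformly random prime in
$[n^c,2n^c]$. Then $\beta=O(1)$ and $F=O(hn^\rho)$. We keep a single data
structure of Theorem~\ref{t:lazy}, for the current graph $G$. A query runs the
stages of Section~\ref{s:search} with $\cost(u)=1$. A stage with anchor $a$
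consists of the single call $\Rlx(G,V_a,0,U)$.

\paragraph{Running time} Assume for now that all zero tests are faithful. Each
stage is correct by~\eqref{e:layer}. By Lemma~\ref{l:anchors}, the anchor layers
have $O(n/h)$ vertices in total. A call has at most $|V_a|n$ misleading pairs,
and each target receives a finite label once. By Lemma~\ref{l:relax} and
Theorem~\ref{t:lazy}, queries and updates take
\[
\Ot\left(\frac{n^2}{h}+hn^{1+\rho}\right)
\]
time. For $h=\Theta(n^{(1-\rho)/2})$ this is $\Ot(n^{(3+\rho)/2})$. We abort any
query that exceeds this bound, so that the bound holds for every choice of $q$.

\paragraph{Error probability} Fix an adaptive adversary that makes polynomially
many operations, and fix its random choices. Consider the ideal run, in which
every zero test is decided on the actual integer count. This includes the tests
that set the stored bits. Neither the ideal run nor the operations issued by the
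adversary in it depend on $q$.

The ideal run tests polynomially many integers, all in $[0,n^{h+2}]$. A nonzero
one has at most $h+2$ prime divisors in $[n^c,2n^c]$, and this interval contains
$\Omega(n^c/\log n)$ primes. So for large enough $c$, with high probability, $q$
divides none of the nonzero tested integers. In that case the real run agrees
with the ideal run, test by test, and all its answers are correct.

\begin{theorem}\label{t:rand}
There is a Monte Carlo data structure for an unweighted digraph under
single-edge updates that reports the exact distances from any query source, with
polynomial preprocessing time and $n^{(3+\rho)/2+o(1)}=n^{7/4+o(1)}$ worst-case
update and query time. Over any polynomial number of operations, all answers are
correct with high probability, even against an adaptive adversary.
\end{theorem}

\section{A barrier at $n^{5/3}$}\label{s:barrier}

Let $t=\lceil n^{2/3}\rceil$ and $W=\lceil n/t\rceil$. Consider the following
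min-plus analogue of the hinted matrix-vector problems of~\cite{BNS19}.
\begin{enumerate}
\item Preprocess, in polynomial time, an $n\times t$ matrix $A$ and a
$t\times n$ matrix $B$, both with entries in $\{0,\dots,W-1\}$.
\item Receive a permutation $\pi$ of $\{1,\dots,t\}$ as a hint.
\item Receive an index $i$, and output $\min_j(A[i,j]+B[\pi(j),l])$ for every
$l$.
\end{enumerate}
There are two standard algorithms. One computes the whole product in part 2, by
encoding the entries as monomials. Its time bound is
$W\cdot\MM(n,t,n)\ge Wn^2=\Theta(n^{7/3})$. The other waits, and spends
$nt=\Theta(n^{5/3})$ time in part 3.

\begin{proposition}
Suppose that, for some $\epsilon>0$, exact single-source distances in unweighted
digraphs can be maintained under edge insertions with polynomial preprocessing
time and $O(n^{5/3-\epsilon})$ worst-case update and query time. Then the hinted
problem can be solved with $O(n^{7/3-\epsilon})$ time for part 2 and
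$O(n^{5/3-\epsilon})$ time for part 3.
\end{proposition}

\begin{proof}
We use the usual encoding of small weights by paths (see, e.g.,~\cite{CWX21}).
Create vertices $u_i$ and $v_l$ for $i,l\in\{1,\dots,n\}$. For each
$j\in\{1,\dots,t\}$, create two paths
\[
y_{j,W-1}\to\dots\to y_{j,0}\qquad\text{and}\qquad
z_{j,0}\to\dots\to z_{j,W-1}.
\]
Add the edges $u_i\to y_{j,A[i,j]}$ and $z_{j,B[j,l]}\to v_l$ for all $i,j,l$.
This graph has $O(n)$ vertices, and we preprocess it in part 1. In part 2,
insert the $t$ edges $y_{j,0}\to z_{\pi(j),0}$. Now
$\dist(u_i,v_l)=3+\min_j(A[i,j]+B[\pi(j),l])$, so one query from $u_i$ solves
part 3.
\end{proof}

We offer this as a barrier and not as a lower bound under an established
hypothesis. We know of no algorithm for the hinted problem with these bounds.
On the other hand, the Boolean hinted conjectures have recently been refuted for
much thinner matrices~\cite{AW26}.

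\appendix
\section{Algebraic data structure (Theorem~\ref{t:lazy})}\label{s:algebraic}

The construction is the standard one; compare \cite[Lemma~A.1]{BK23}. We include
it because we need access to its internal representation, and because $q$ need
not be prime. An operation in $\ring$ takes $\Ot(h\beta)$ time. Let
$p=\lceil n^\rho\rceil$, and let $N_i$ be the matrix $N_\Gamma$ after $i$
updates.

\paragraph{Initialization} Compute $A,A^2,\dots,A^h$ modulo $q$ by repeated
multiplication by the $0/1$ matrix $A$. After splitting the entries into words,
each product takes $\Ot(\MM(n\beta,n,n))$ time. Prefix sums of the coefficients
give the counts and their zero bits. The snapshot is the initial graph, and $L$
and $R$ are empty.

\paragraph{Edge updates} Suppose that update $i$ adds $\sigma\in\{1,-1\}$ to
$A[y,z]$. By the Sherman--Morrison identity,
\[
N_i=N_{i-1}+
\frac{\sigma x}{1-\sigma x\,N_{i-1}[z,y]}\;N_{i-1}[\cdot,y]\;N_{i-1}[z,\cdot].
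\]
The denominator has the form $1-g$, where $x$ divides $g$. Its inverse in
$\ring$ is therefore $\prod_{j=0}^{\lfloor\log_2h\rfloor}(1+g^{2^j})$, and no
division in $\Z_q$ is needed.

We obtain the required column and row of $N_{i-1}$ from $N_{\snap}+LR$ with
$O(nm)$ ring operations. We append the scaled column to $L$ and the row to $R$.
So each update contributes one rank-one term, and $N_i-N_{i'}$ is the sum of the
terms of updates $i'+1,\dots,i$.

\paragraph{Worst-case update time} For $j\ge1$, after update $jp$ the snapshot
matrix is $N_{(j-1)p}$. At that moment we start computing $N_{jp}$, in separate
memory, by adding the $p$ oldest rank-one terms to the snapshot matrix. This is
one product of an $n\times p$ by a $p\times n$ matrix over $\ring$. Together
with the new counts and zero bits, it takes
$\Ot(h\beta\cdot\MM(n,p,n))=\Ot(h\beta n^{1+2\rho})$ time.

We spread this work evenly over the next $p$ updates. Then we switch to the new
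snapshot and discard those $p$ terms. Hence $m\le2p$ at all times, and every
update takes $\Ot(h\beta n^{1+\rho})=\Ot(nF)$ time. \qed

\end{document}
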